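\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hC}{\widehat{\mathcal{C}}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Infinitely solvable knots with large four-genera]{Infinitely solvable knots with large four-genera, and topological concordance in homology spheres}
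\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find knots in homology spheres that are $h$-solvable for all $h$ at once, but have arbitrarily large topological $4$-genus in a contractible $4$-manifold. We also prove that not every knot in a homology sphere is topologically concordant to a knot in $S^3$. An exceptional fiber of the Poincar\'e sphere is an example, and the cokernel of the map between the two concordance groups has infinite rank. No term of the solvable filtration detects either phenomenon. Our obstruction is a finite dimensional count of flat $SO(3)$ connections. It depends only on Poincar\'e duality, and so applies to topological $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Every integral homology $3$-sphere $Y$ bounds a compact contractible topological $4$-manifold, by Freedman~\cite{Fr}. For a knot $K\subset Y$, the \emph{$4$-genus} $g_4(K)$ is the least genus of a locally flat orientable surface bounded by $K$ in such a manifold, and $K$ is \emph{slice} if $g_4(K)=0$. When $Y=S^3$ these are the usual topological notions.

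Cochran, Orr and Teichner~\cite{COT} gave a second measure of how close a knot is to being slice. They defined a sequence of conditions, called \emph{$h$-solvability}, which we recall in Section~\ref{sec:solvable}. The larger $h$ is, the deeper in the derived series one has to look for an obstruction to slicing an $h$-solvable knot. Cha~\cite{Cha} asked whether such knots can nonetheless have large $4$-genus. Work of Gilmer~\cite{Gi} and Cha gave examples in $S^3$ for $h=0,1$, and Cha, Miller and Powell~\cite{CMP} gave examples for $h=2$. The limiting case asks whether the filtration misses anything at all. Its first half is recalled as an open problem in~\cite{CMP}.

\begin{quest}\label{q:one}
Must a knot that is $h$-solvable for every $h$ be slice? If not, can its $4$-genus be arbitrarily large?
\end{quest}

The reach of the filtration is also at issue in a second problem. Let $\cC$ be the topological concordance group of knots in $S^3$, and let $\hC$ be the group of knots in homology spheres, modulo locally flat concordance in topological homology cobordisms. A.~Levine~\cite{Le} showed that the smooth analogue of the natural map $\cC\to\hC$ is not onto.

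\begin{quest}[see~\cite{Da}]\label{q:two}
Is every knot in a homology sphere topologically concordant to a knot in $S^3$?
\end{quest}

Davis~\cite{Da} gave evidence for the answer `yes'. He proved that for every knot $K$ in a homology sphere and every $h$, there is a knot $J\subset S^3$ such that $K\#{-J}$ is $h$-solvable. So a negative answer to either question needs an obstruction from beyond the solvable filtration, which rules out Tristram-Levine signatures, Casson-Gordon invariants and the usual $L^{(2)}$-signatures.

We give such an obstruction. It settles Question~\ref{q:one} for knots in homology spheres, and it settles Question~\ref{q:two}.

\begin{thm}\label{thm:genus}
For each $g$, some knot $K$ in a homology sphere is $h$-solvable for all $h$ and has $g_4(K)>g$. Moreover, $K$ bounds a smooth disc in a smooth homology ball, and for each $h$ it bounds a smooth disc in a simply connected $4$-manifold whose exterior is an $h$-solution.
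\end{thm}

Write $d(K)$ for the least genus of a locally flat cobordism, in a topological homology cobordism, from $K$ to some knot in $S^3$. Thus $d(K)=0$ exactly when $K$ lies in the image of $\cC\to\hC$.

\begin{thm}\label{thm:coker}
The exceptional fiber of order $5$ in the Poincar\'e sphere is not topologically concordant to any knot in $S^3$. For each $g$, the group $\hC$ has a subgroup isomorphic to $\Z^\infty$ whose nonzero elements all satisfy $d(K)>g$. In particular, the cokernel of $\cC\to\hC$ has infinite rank.
\end{thm}

The method also constrains topological concordances between knots in $S^3$.

\begin{thm}\label{thm:torus}
Every $SU(2)$ representation of a torus knot group extends over the exterior of every locally flat concordance, in a topological homology cobordism, from that torus knot to another knot.
\end{thm}

We do not settle Question~\ref{q:one} for knots in $S^3$, nor the conjecture of~\cite{CMP} that the multiples of a non-torsion $h$-solvable knot have unbounded $4$-genus. Our contradictions come from a nontrivial representation of a knot group that kills the meridian, and a knot in $S^3$ has none.

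\subsubsection*{Summary of the construction and proof}

Our examples are built from an exceptional fiber $K$ of a Brieskorn sphere with $n+1$ exceptional fibers. Let $W$ be the exterior of a cobordism of genus $g<n-1$ from $K$ to itself. We show that a suitable abelian representation $\pi_1(W)\to SO(3)$ belongs to a connected family of representations. If the order of the fiber $K$ is large enough, the image of the meridian tends to the identity along this family, while the representations stay far from the trivial one. This is impossible if the ambient manifold is simply connected. It is also impossible if the cobordism passes through a knot in $S^3$.

The difficulty is that nothing is known about $\pi_1(W)$, so its representation variety may be very singular. We cap off both ends of $W$, and describe the representation variety as the zero set of a curvature map on a finite dimensional manifold. Any direction in which the curvature tends to zero is isotropic for a twisted intersection form. Hence about half of the equations are redundant. The remaining ones have positive index at the abelian representation, and a parity argument shows that its component cannot close up.

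\subsubsection*{Coefficient systems: comparison with earlier methods}

The arguments of \cite{Gi,COT,Cha,CMP} extend a representation with solvable image over a $4$-manifold, one abelian layer at a time. Our representations are not of this kind. For the Poincar\'e sphere, the one that gives the contradiction maps the knot group onto the simple group $A_5$.

Several ideas are borrowed. Capping off a Seifert fibered space with its mapping cylinder, and counting the ends of a one dimensional $SO(3)$ moduli space at reducibles, comes from Fintushel and Stern~\cite{FS}. Discarding the negative part of a self-dual obstruction space is the device used by Borisov and Joyce~\cite{BJ} for sheaves on Calabi-Yau fourfolds. Building a connection from an approximate cocycle by means of projections follows the theory of almost flat bundles~\cite{CGM}. We prove the versions that we need.

\subsubsection*{The smooth category}

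In the smooth category, analogues of the assertions of Theorem~\ref{thm:coker} were obtained with Heegaard Floer homology by Levine~\cite{Le}, Hom, Levine and Lidman~\cite{HLL}, Zhou~\cite{Zh}, and Hom, Stoffregen and Zhou~\cite{HSZ}. The smooth version of Theorem~\ref{thm:torus} was proved with singular instanton homology, by Daemi and Scaduto~\cite{DS} for traceless representations and by Imori~\cite{Im} in general. We follow them in reducing to cobordisms from a knot to itself. None of these arguments applies to locally flat surfaces. Theorem~\ref{thm:genus} may be compared with Taubes' theorem~\cite{Ta} that the connected sum of the Poincar\'e sphere with its mirror bounds no smooth contractible manifold, whose topological analogue is false.

\subsubsection*{Organization of the paper}

Sections~\ref{sec:solvable} and~\ref{sec:seifert} contain background on cobordisms, solvability and Seifert fibered knots. Section~\ref{sec:main} states our technical result, Theorem~\ref{thm:main}, and deduces the theorems above. Section~\ref{sec:curvature} studies the curvature map, and Section~\ref{sec:deform} uses it to deform abelian representations. Section~\ref{sec:cobordism} caps off the exterior of a cobordism and proves Theorem~\ref{thm:main}. Section~\ref{sec:solutions} constructs the $h$-solutions promised in the last sentence of Theorem~\ref{thm:genus}.

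\section{Cobordisms and the solvable filtration}\label{sec:solvable}

The $3$- and $4$-manifolds below are compact and oriented, and $4$-manifolds are topological unless we say otherwise. Embedded surfaces are connected, oriented and locally flat. A knot $K$ in a homology sphere $Y$ has an exterior $E_K$, a meridian $\mu$, a zero-framed longitude $\lambda$, and a zero-surgery manifold $M_K$. The inverse $-K\subset -Y$ has the same knot group and meridian, and has longitude $\lambda^{-1}$.

A \emph{cobordism} from $K_0\subset Y_0$ to $K_1\subset Y_1$ is a properly embedded surface $F$, with boundary $-K_0\sqcup K_1$, in an integral homology cobordism $V$ from $Y_0$ to $Y_1$. It has a tubular neighborhood $F\times D^2$ by \cite[Section~9.3]{FQ}. Its exterior $W$ has
\[
 \partial W=E_{K_0}\cup (F\times S^1)\cup E_{K_1}.
\]
By excision $H_1(W)\cong\Z$, generated by $\mu$. We may choose the trivialization so that $F\times\mathrm{pt}$ is bounded by the two zero-framed longitudes. If $F$ has genus $g$ then $\chi(W)=\chi(V)-\chi(F)=2g$. Finally, $\pi_1(V)$ is the quotient of $\pi_1(W)$ by the normal closure of $\mu$.

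We use two standard moves, neither of which changes the genus.
\begin{enumerate}
\item[(M1)] A surface bounded by $K\#{-K}$ in a homology ball gives a cobordism from $K$ to itself, with the same ambient fundamental group. Attach a $3$-handle pair $(D^3\times I,D^1\times I)$ along the connected sum sphere.
\item[(M2)] A cobordism from $K_0\# K_1$ to $J$ gives a cobordism from $K_0$ to $J\#{-K_1}$. Attach such a $3$-handle pair, and then remove a neighborhood of an arc in the surface that joins $K_1$ to $J$.
\end{enumerate}

\begin{defn}[\cite{COT}, in the form used in \cite{CMP}]
An \emph{$h$-solution} for $K$ is a spin $4$-manifold $W$ with boundary $M_K$ such that $H_1(M_K)\to H_1(W)$ is an isomorphism, and such that $H_2(W)$ is generated by embedded surfaces $D_1,L_1,\dots,D_k,L_k$ with the following properties. Their normal bundles are trivial. Their only intersections are one transverse point of $D_j\cap L_j$ for each $j$. Their fundamental groups map into the derived subgroup $\pi_1(W)^{(h)}$. The knot $K$ is \emph{$h$-solvable} if it has an $h$-solution.
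\end{defn}

\begin{lem}\label{lem:solvable}
For any knot $K$ in a homology sphere $Y$, the knot $K\#{-K}$ bounds a smooth disc in a smooth homology ball, and is $h$-solvable for all $h$.
\end{lem}

\begin{proof}
Remove from $(Y,K)$ a small open ball pair and take the product with an interval. The exterior of the resulting disc is $E_K\times I$. It has $H_2=0$, and is an $h$-solution with $k=0$.
\end{proof}

\section{Seifert fibered knots and their representations}\label{sec:seifert}

Let $G=SO(3)$. Let $R(\theta)$ be the rotation by $\theta$ about the third coordinate vector $e_3$, and let $\T\subset G$ be the circle of these rotations. As a representation of $\T$, the Lie algebra of $G$ is $\g=\ft\oplus\C$, where $\T$ acts trivially on $\ft\cong\R$ and with weight one on $\C$. We call a representation \emph{abelian} if its image is abelian.

\begin{lem}\label{lem:central}
Suppose $\mu\in\pi$ generates $H_1(\pi)$, and $\rho\colon\pi\to G$ has $\rho(\mu)\in\T$. Then $\rho$ is abelian if and only if $\rho(\pi)\subset\T$. This holds whenever $\rho(\pi)$ commutes with a nontrivial element of $\T$.
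\end{lem}

\begin{proof}
An abelian image is generated by $\rho(\mu)$. The centralizer of a nontrivial element of $\T$ lies in the normalizer $O(2)$ of $\T$, and a homomorphism $\pi\to O(2)/\T$ that kills $\mu$ is trivial.
\end{proof}

The only property of $S^3$ that we use is the following well known one.

\begin{lem}\label{lem:sphere}
For a knot $J\subset S^3$, every representation $\rho\colon\pi_1(E_J)\to G$ with $\rho(\mu)$ sufficiently close to $1$ is abelian.
\end{lem}

\begin{proof}
Take a Wirtinger presentation with $m$ generators and $m-1$ relators. The map $G^m\to G^{m-1}\times G$ that evaluates the relators and $\mu$ has invertible derivative at $(1,\dots,1)$, so it is injective near that point. The generators are conjugate to $\mu$. So if $\rho(\mu)$ is close to $1$, then $\rho$ and the abelian representation with the same value on $\mu$ are both close to $(1,\dots,1)$, and must coincide.
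\end{proof}

Let $n\geq2$, let $a_1,\dots,a_n\geq2$ and $r\geq1$ be pairwise coprime, and put $a=a_1\cdots a_n$. We write $K(a_1,\dots,a_n;r)$ for the fiber of order $r$ in the Brieskorn homology sphere $\Sigma(a_1,\dots,a_n,r)$. For example, $K(p,q;1)$ is a torus knot. The exterior $E$ is Seifert fibered over a disc with $n$ exceptional fibers. The class $f$ of a regular fiber is central in $\pi_1(E)$, and
\[
 \Gamma:=\pi_1(E)/\langle f\rangle=\langle x_1,\dots,x_n\mid x_1^{a_1},\dots,x_n^{a_n}\rangle .
\]
The peripheral subgroup is generated by $f$ and an element $c$ that maps to $x_1\cdots x_n$. The group $H_1(\Gamma)$ is cyclic of order $a$ and is generated by $c$. Hence we may orient $f$ so that it is homologous to $\mu^a$ in $E$. On $\partial E$, the curves $\mu$ and $\lambda$ have intersection numbers $\pm r$ and $\pm a$ with $f$. So for one orientation of the knot, which we fix, there is a sign $\varepsilon$ with
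\begin{equation}\label{eq:peripheral}
 \mu=c^{r},\qquad \lambda=c^{\varepsilon a}\qquad\text{in }\Gamma .
\end{equation}
Nothing below depends on the orientation of the Brieskorn sphere.

\section{Main theorem and examples}\label{sec:main}

All of our results follow from the next theorem. Base points are chosen in $F\times S^1$, and the symbols $f,c,x_i,\lambda$ refer to the incoming end of the cobordism.

\begin{thm}\label{thm:main}
Let $K=K(a_1,\dots,a_n;r)$, and let $W$ be the exterior of a cobordism $F$ of genus $g<n-1$ from $K$ to itself. Let $\rho_0\colon\pi_1(W)\to\T$ satisfy $\rho_0(f)=1$, and $\rho_0(x_i)\neq1$ for all $i$. Then $\rho_0$ lies in a path connected set $Z_0\subset\Hom(\pi_1(W),G)$ with the following properties.
\begin{enumerate}
\item Each $\rho\in Z_0$ kills $f$, sends each $x_i$ to a conjugate of $\rho_0(x_i)$, sends $\pi_1(F\times S^1)$ into $\T$, and has $\rho(\mu)\neq1$.
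\item Either $Z_0$ contains an abelian representation other than $\rho_0$, or $\rho(\mu)$ comes arbitrarily close to $1$ as $\rho$ ranges over $Z_0$.
\end{enumerate}
\end{thm}

We will use the theorem in the following way. Write $\rho_0(c)=R(\gamma_0)$, and let $I$ be the component of $\R\smallsetminus\frac{2\pi}{r}\Z$ containing $\gamma_0$. By (1) and \eqref{eq:peripheral}, there is a continuous function $\gamma\colon Z_0\to I$ with $\gamma(\rho_0)=\gamma_0$ and
\begin{equation}\label{eq:gamma}
 \rho(c)=R(\gamma),\qquad \rho(\mu)=R(r\gamma),\qquad\rho(\lambda)=R(\varepsilon a\gamma).
\end{equation}
An abelian member of $Z_0$ is determined by its value of $\gamma$, which lies in $\frac{2\pi}{a}\Z$. So the second alternative in (2) holds provided that
\begin{equation}\label{eq:single}
 I\cap\tfrac{2\pi}{a}\Z=\{\gamma_0\}.
\end{equation}
Condition \eqref{eq:single} always holds if $r>a$. It also holds if $a/2<r<a$ and $\gamma_0=2\pi/a$, since then $I=(0,2\pi/r)$. Note that the abelian representation with $\rho_0(f)=1$ and $\gamma_0=2\pi/a$ is faithful on $H_1(\Gamma)$, so it is nontrivial on each $x_i$.

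\subsection{Example 1: infinitely solvable knots with large 4-genus}

\begin{prop}\label{prop:genus}
If $K=K(a_1,\dots,a_n;r)$ and $2r>a$, then $g_4(K\#{-K})\geq n-1$.
\end{prop}

\begin{proof}
Otherwise (M1) gives a cobordism of genus less than $n-1$ from $K$ to itself in a simply connected homology cobordism $V$. Apply Theorem~\ref{thm:main} with $\gamma_0=2\pi/a$. By \eqref{eq:single} and the compactness of $\Hom(\pi_1(W),G)$, there is a limit $\rho$ of members of $Z_0$ with $\rho(\mu)=1$. It factors through $\pi_1(V)=1$. But $\rho(x_1)$ is conjugate to $\rho_0(x_1)\neq1$.
\end{proof}

With Lemma~\ref{lem:solvable}, this proves Theorem~\ref{thm:genus} apart from the simply connected solutions, which are built in Proposition~\ref{prop:solutions}. Taking $K=K(2,5;7)$ gives a non-slice example in a homology sphere that bounds a smooth contractible manifold, since $\Sigma(2,5,7)$ does~\cite{AK}.

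\subsection{Example 2: knots far from every knot in $S^3$}

Suppose there is a cobordism of genus $g$ from $K$ to a knot $K'$. Following it by its reverse gives a cobordism of genus $2g$ from $K$ to itself, which we call the \emph{double}. Its exterior contains $E_{K'}$. The knots $K$ and $K'$ have meridians that are homotopic in $F\times S^1$, and longitudes that are homologous there. So if $2g<n-1$, each $\rho\in Z_0$ restricts to a representation of $\pi_1(E_{K'})$ whose values on the meridian and longitude of $K'$ are again given by \eqref{eq:gamma}.

\begin{prop}\label{prop:distance}
If $K=K(a_1,\dots,a_n;r)$ and $2r>a$, then $d(K)\geq (n-1)/2$.
\end{prop}

\begin{proof}
Otherwise apply Theorem~\ref{thm:main}, with $\gamma_0=2\pi/a$, to the double of a cobordism to a knot $J\subset S^3$. By \eqref{eq:single} and Lemma~\ref{lem:sphere}, some $\rho\in Z_0$ with $\gamma\neq\gamma_0$ is abelian on $\pi_1(E_J)$. Then $\rho(\lambda)=1$, so $\gamma\in\frac{2\pi}{a}\Z$ by \eqref{eq:gamma}. This contradicts \eqref{eq:single}.
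\end{proof}

The knot $K(2,3;5)$ gives the first assertion of Theorem~\ref{thm:coker}.

\subsection{Example 3: an independent family}

Fix $n\geq2$. For $j=1,2,\dots$ choose pairwise coprime integers $a_{j,1},\dots,a_{j,n}\geq 2$, with product $A_j$, so large that
\[
 \sum_{i}\frac1{a_{j,i}}<\frac12\qquad\text{and}\qquad \sum_i\frac1{a_{j,i}}<\frac1{A_l}\quad\text{for all }l<j .
\]
Put $K_j=K(a_{j,1},\dots,a_{j,n};A_j+1)$. The next proposition completes the proof of Theorem~\ref{thm:coker}.

\begin{prop}
If the integers $m_1,\dots,m_N$ are not all zero, then $d(\#_j\, m_jK_j)\geq(n-1)/2$.
\end{prop}

\begin{proof}
We may assume that $m:=m_N>0$. Write $K=K_N$, $a_i=a_{N,i}$, $a=A_N$ and $r=a+1$. If the conclusion fails, then (M2) gives a cobordism of genus $g$, with $2g<n-1$, from $K$ to
\[
 K'=J\;\#\;(m-1)(-K)\;\#\;\mathop{\#}_{j<N}(-m_jK_j)
\]
for some $J\subset S^3$. Apply Theorem~\ref{thm:main} to its double, with $\rho_0(f)=1$ and $\rho_0(x_i)=R(2\pi/a_i)$. Take $\gamma_0=2\pi\sum_i1/a_i$. Then $\gamma_0<\pi$, and $\gamma_0<2\pi/A_j$ for all $j<N$.

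The angle of a product of rotations is at most the sum of their angles. Hence $\gamma\in[-\gamma_0,\gamma_0]+2\pi\Z$ on $Z_0$, and so $\gamma\leq\gamma_0$ by connectedness. Since $a\gamma_0\in2\pi\Z$, we have $\rho(\mu)=R(\theta)$ with $\theta=\gamma_0+r(\gamma-\gamma_0)$. The function $\theta$ never lies in $2\pi\Z$, so $0<\theta\leq\gamma_0$. As $r>a$, condition \eqref{eq:single} holds, and $\theta$ takes arbitrarily small values.

The group of $K'$ is the amalgamated product of the groups of its summands along $\mu$, and its longitude is the product of their longitudes. The centralizer of $R(\theta)$ is $\T$, so every $\rho\in Z_0$ sends the peripheral subgroup of each summand into $\T$. By Lemma~\ref{lem:central}, on each Seifert fibered summand $\rho$ either is abelian or kills the regular fiber.

On a summand $\pm K_j$ with $j<N$, an abelian $\rho$ sends the regular fiber to $R(A_j\theta)\neq1$. The two possibilities therefore divide $Z_0$ into disjoint closed sets. Since $\rho_0$ is abelian, every $\rho\in Z_0$ is abelian on this summand, and kills its longitude. For small $\theta$ the same holds on $J$, by Lemma~\ref{lem:sphere}. On a summand $-K$, the $r$th power of the longitude is sent to $1$ in the first case. In the second case it is sent to $R(-\varepsilon a\theta)$, by \eqref{eq:peripheral}.

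Now compare the $r$th powers of the longitudes of $K$ and $K'$. For small $\theta$ we get $R(\varepsilon a\theta)=R(-\varepsilon ka\theta)$ for some $k$ with $0\leq k\leq m-1$. This is impossible once $\theta<2\pi/(ma)$.
\end{proof}

\subsection{Example 4: torus knots}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $K=K(p,q;1)$, and let $W_0$ be the exterior of the concordance. The inclusion $E\to W_0$ is a homology equivalence, so abelian representations extend. Let $\alpha$ be an irreducible $SU(2)$ representation of $\pi_1(E)$. Its projection $\bar\alpha$ to $G$ kills $f$, and sends $x_i$ to a rotation by some $\theta_i\in(0,\pi]$. Apply Theorem~\ref{thm:main} to the double, with $\rho_0(f)=1$ and $\rho_0(x_i)=R(\theta_i)$.

The elements $\rho(x_1)$ and $\rho(x_2)^{-1}$ lie in fixed conjugacy classes of different orders, so $\rho(\mu)=\rho(x_1)\rho(x_2)$ stays away from $1$. Hence there is a path $\rho_t$ in $Z_0$ from $\rho_0$ to a different abelian representation $\rho_1$. Choose continuous unit vectors $v_i(t)$, with $v_i(0)=e_3$, so that $\rho_t(x_i)$ is the rotation by $\theta_i$ about $v_i(t)$. Lifting the identity $\rho_t(x_1)\rho_t(x_2)=R(\gamma)$ to the unit quaternions gives
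\[
 \pm\cos\tfrac{\gamma}{2}=\cos\tfrac{\theta_1}2\cos\tfrac{\theta_2}2-\sin\tfrac{\theta_1}2\sin\tfrac{\theta_2}2\;v_1\cdot v_2 ,
\]
where $\gamma\in(0,2\pi)$ and the sign is independent of $t$. So $v_1\cdot v_2$ determines $\gamma$. At $t=1$ we have $v_i=\pm e_3$ and $\gamma\neq\gamma_0$, which forces $v_1\cdot v_2=-1$. Thus $v_1\cdot v_2$ takes every value in $[-1,1]$, and some $\rho_t$ restricts to a conjugate of $\bar\alpha$.

Therefore $\bar\alpha$ extends over $W_0$. The extension lifts to $SU(2)$ because $H^2(W_0;\Z/2)=0$. The lift can be chosen to restrict to $\alpha$ because $H^1(W_0;\Z/2)\cong H^1(E;\Z/2)$.
\end{proof}

The proof of Theorem~\ref{thm:main} occupies the next three sections.

\section{Controlling the curvature of lattice connections}\label{sec:curvature}

In this section and the next, $X$ is a connected $4$-manifold whose boundary has components $S,L_1,\dots,L_m$. We assume that each $\pi_1(L_j)$ is finite, that the base point lies in $S$, and that we are given a central element $\mu\in\pi_1(S)$ which generates $H_1(X)$. We study
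\[
 Z=\{\rho\in\Hom(\pi_1(X),G)\mid\rho(\pi_1(S))\subset\T,\ \rho(\mu)\neq1\}.
\]
The group $\T$ acts on $Z$ by conjugation. By Lemma~\ref{lem:central}, the fixed points are the abelian representations, and the action is free elsewhere. The set $Z$ is semi-algebraic, so its components are open and path connected.

A point $z\in Z$ defines a local system $\g_z$, and we put $h^i(z)=\dim H^i(X;\g_z)$. Over $S$ it splits as $\ft\oplus\C_z$. The central element $\mu$ acts on $\C_z$ by a scalar other than $1$, so $H^0$ and $H^1$ of $\C_z$ vanish. By duality,
\begin{equation}\label{eq:acyclic}
 H^*(S;\C_z)=0 .
\end{equation}

\subsection{A finite dimensional model}

The pair $(X,\partial X)$ is homotopy equivalent to a finite simplicial pair, since a compact manifold has the homotopy type of a finite complex~\cite{We}. We replace it by such a pair, without changing the notation. From now on we use only Poincar\'e-Lefschetz duality. Order the vertices, and represent the fundamental class by a simplicial chain $[X]=\sum n_\sigma\sigma$ whose boundary lies in $\partial X$. Fix a maximal tree that meets each boundary component in a maximal tree.

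A \emph{lattice connection} $u$ assigns an element $u_{ij}\in G$ to each oriented edge $ij$, with $u_{ji}=u_{ij}^{-1}$. It is \emph{flat} on a subcomplex if $u_{ij}u_{jk}u_{ki}=1$ for every triangle of that subcomplex. Let $U$ be the set of lattice connections that are trivial on the tree, flat on $\partial X$ and $\T$-valued on $S$, and that have nontrivial holonomy around $\mu$. Then
\[
 U\cong\{\alpha\in\Hom(\pi_1(S),\T)\mid\alpha(\mu)\neq1\}\times\prod_j\Hom(\pi_1(L_j),G)\times G^k
\]
for some $k$. The first factor is open in a compact abelian Lie group. Each $\Hom(\pi_1(L_j),G)$ is a finite union of conjugation orbits, because $H^1(\pi_1(L_j);\g)=0$ for every action on $\g$. So $U$ is a smooth manifold, on which $\T$ acts by conjugation. The flat elements of $U$ form the set $Z$.

Let $C^i$ be the space of $\g$-valued functions on the $i$-simplices. Let $C\subset C^2$ consist of those that vanish on $\partial X$. Give these spaces the $\ell^2$ norms coming from an invariant inner product on $\g$. For $u\in U$ define
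\begin{align*}
 (d_uv)(i_0\dots i_{p+1})&=\Ad(u_{i_0i_1})v(i_1\dots i_{p+1})+\sum_{l\geq1}(-1)^lv(i_0\dots\widehat{i_l}\dots i_{p+1}),\\
 q_u(v)&=\sum_{\sigma=(i_0\dots i_4)}n_\sigma\big\langle v(i_0i_1i_2),\Ad(u_{i_0i_2})v(i_2i_3i_4)\big\rangle\qquad(v\in C).
\end{align*}
For $z\in Z$, the operator $d_z$ is the coboundary with coefficients in $\g_z$, and on cocycles $q_z$ is the cup square evaluated on $[X]$. Write $B_z=\ker(d_z|_C)$ for the space of relative $2$-cocycles. On an invariant neighborhood of $Z$ in $U$, define the \emph{curvature}
\[
 \kappa(u)\in C,\qquad\kappa(u)(ijk)=\log(u_{ij}u_{jk}u_{ki})\quad(i<j<k).
\]
It is smooth and $\T$-equivariant, and its zero set is $Z$.

\begin{lem}\label{lem:linear}
Let $z\in Z$.
\begin{enumerate}
\item The image of $D_z\kappa$ is the radical of $q_z|_{B_z}$.
\item The kernel of $D_z\kappa$, modulo the tangent space to the $\T$-orbit of $z$, is $H^1(X;\g_z)$.
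\item The number $\rk(d_z|_C)-\rk D_z\kappa$ is a locally constant function of $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify a variation $u_{ij}=\exp(\xi_{ij})z_{ij}$, for $i<j$, with the cochain $\xi\in C^1$. Then $D_z\kappa(\xi)=d_z\xi$. Let $\mathcal A\subset C^1$ consist of the cochains that restrict to cocycles on $\partial X$. The tangent space $T_zU$ consists of the elements of $\mathcal A$ that vanish on the tree and are $\ft$-valued on $S$.

We claim that
\[
 \mathcal A=T_zU+d_zC^0\qquad\text{and}\qquad T_zU\cap d_zC^0=d_z\ft ,
\]
where $\ft$ denotes the constant $\ft$-valued $0$-cochains. Let $\xi\in\mathcal A$. By \eqref{eq:acyclic} we can subtract a coboundary to make $\xi$ take values in $\ft$ on $S$. There is then a unique $\eta\in C^0$ which vanishes at the base point and has $d_z\eta=\xi$ on the tree. It is $\ft$-valued on $S$, so $\xi-d_z\eta\in T_zU$. Next, if $d_z\eta\in T_zU$ then $\eta$ is constant, and its $\C$ component is parallel on $S$. By \eqref{eq:acyclic} that component is zero. This proves the claim.

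The space $d_z\ft$ is tangent to the orbit, so (2) follows. The claim also shows that the image of $D_z\kappa$ is $d_z\mathcal A$, which is the kernel of $B_z\to H^2(X;\g_z)$. Duality identifies this kernel with the radical, which proves (1).

By \eqref{eq:acyclic} we have $H^0(X;\g_z)\subset\ft$, so $\dim d_z\ft=1-h^0(z)$. Hence
\[
 \rk D_z\kappa=\dim_zU-1+h^0(z)-h^1(z).
\]
The groups $H^i(X,\partial X;\g_z)$ have dimensions $h^1(z)$ and $h^0(z)$ for $i=3$ and $i=4$, and vanish for $i>4$. Taking an alternating sum over degrees $i\geq3$ of the relative cochain complex shows that $\rk(d_z|_C)$ is a constant plus $h^0(z)-h^1(z)$. This gives (3).
\end{proof}

\subsection{Limits of the curvature are isotropic}

The next proposition replaces the anti-self-duality equation in our argument.

\begin{prop}\label{prop:isotropic}
Suppose that $u_k\in U\smallsetminus Z$ converge to $z\in Z$, and that $\kappa(u_k)/\|\kappa(u_k)\|$ converges to $v$. Then $d_zv=0$ and $q_z(v)=0$.
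\end{prop}

\begin{proof}
We use differential forms that are smooth on each closed simplex and agree on common faces. Integration over simplices is a cochain map from such forms to simplicial cochains, and it induces an isomorphism on cohomology taking wedge products to cup products. This is the simplicial de Rham theorem \cite[Chapter~2]{Du}, whose proof applies unchanged to pairs and to local coefficients.

\emph{Step 1: a connection for each $u$.} Let $t_i$ be the barycentric coordinates, and put $\phi_i=t_i/(\sum_jt_j^2)^{1/2}$. For $x\in X$, let $e_u(x)$ be the symmetric matrix with $3\times3$ blocks $\phi_i(x)\phi_j(x)u_{ij}$, indexed by pairs of vertices. Here $u_{ii}=1$, and the block is zero if the distinct vertices $i,j$ do not span an edge.

If $u$ is flat on a simplex $\sigma$, we can write $u_{ij}=g_i^{-1}g_j$ there. On $\sigma$ we then have $e_u=\psi\psi^T$, where $\psi$ is the column of blocks $\phi_ig_i^{-1}$. Since $\sum\phi_i^2=1$, we have $\psi^T\psi=1$ and $\psi^Td\psi=0$. So $e_u$ is an orthogonal projection of rank three, and $\psi$ is a parallel frame for the connection $e_u\circ d$ on its image.

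For $u$ near $z$, the matrix $e_u(x)$ is therefore close to a projection. Let $p_u(x)$ be its spectral projection for the eigenvalues near $1$. The image of $p_u$ is a rank three bundle over $X$, with the metric connection $p_u\circ d$. Let $\Omega_u$ be the curvature of this connection, regarded as a matrix valued $2$-form. On a simplex $\sigma$, it depends smoothly on $u|_\sigma$ and vanishes if $u|_\sigma$ is flat. In particular $\Omega_u=0$ on $\partial X$. The fiber over each vertex is $\R^3$, and parallel transport along an edge from $j$ to $i$ is $u_{ij}$.

\emph{Step 2: the Chern-Weil integral.} Join $z$ to $u$ by a short smooth path in $U$. This gives a connection over $X\times[0,1]$, with curvature $\widetilde\Omega$. The form $\tr(\widetilde\Omega\wedge\widetilde\Omega)$ is closed. It vanishes on $\partial X\times[0,1]$, since $\widetilde\Omega$ vanishes on each slice $\partial X\times\{s\}$ and so is a multiple of $ds$ there. As $\Omega_z=0$, Stokes' theorem gives
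\begin{equation}\label{eq:cw}
 \int_{[X]}\tr(\Omega_u\wedge\Omega_u)=0 .
\end{equation}

\emph{Step 3: passing to the limit.} Let $\sigma$ be a simplex with vertices $0,\dots,p$. Near the flat ones, lattice connections on $\sigma$ are parametrized by the elements $u_{0i}\in G$ and $\kappa(u)(0ij)\in\g$. The flat ones are those with all $\kappa(u)(0ij)=0$. So $\Omega_u|_\sigma$ is a linear combination of the coordinates of the $\kappa(u)(0ij)$, whose coefficients are forms depending smoothly on $u$. Hence $\Omega_{u_k}/\|\kappa(u_k)\|$ converges smoothly on each simplex, to a $2$-form $\omega$ with values in $\g_z$. The form $\omega$ vanishes on $\partial X$. It is closed by the Bianchi identity, and $\int_{[X]}\tr(\omega\wedge\omega)=0$ by \eqref{eq:cw}.

On a triangle $\tau$, use the frame obtained by parallel transport along rays from the first vertex. The connection form in this frame is $O(\|\kappa(u)\|)$. So the holonomy around $\partial\tau$ is
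\[
 \exp\big(\kappa(u)(\tau)\big)=1\pm\int_\tau\Omega_u+O(\|\kappa(u)\|^2),
\]
with a sign depending only on conventions. In the limit $v(\tau)=\pm\int_\tau\omega$. By the de Rham theorem, $v$ is a cocycle and $q_z(v)$ is a constant multiple of $\int_{[X]}\tr(\omega\wedge\omega)=0$.
\end{proof}

\section{Deforming abelian representations}\label{sec:deform}

We keep the notation of Section~\ref{sec:curvature}. Let $b^+(z)$ and $b^-(z)$ be the numbers of positive and negative eigenvalues of $q_z|_{B_z}$. We first discard the redundant equations in $\kappa=0$.

\begin{prop}\label{prop:bundle}
Let $Z_0$ be a compact component of $Z$. There are an invariant connected neighborhood $U_0$ of $Z_0$ in $U$, a $\T$-equivariant vector bundle $\cO\to U_0$, and a smooth equivariant section $s$ of $\cO$ with zero set $Z_0$. They can be chosen so that $\ker D_zs=\ker D_z\kappa$ for all $z\in Z_0$, and so that at a fixed point $z$ the cokernel of $D_zs$ is isomorphic, as a representation of $\T$, to a maximal positive definite invariant subspace of $(B_z,q_z)$.
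\end{prop}

\begin{proof}
Put $k^\pm(z)=\rk(d_z|_C)+b^\pm(z)$. For $\nu>0$ consider the quadratic form on $C$ given by
\[
 P_{u,\nu}(v)=q_u(v)-\nu\|d_uv\|^2+\nu^{-1}\|v\|^2 .
\]
It decreases as $\nu$ increases. For $z\in Z$ it has two properties.
\begin{enumerate}
\item[(a)] For every $\nu$, the form $P_{z,\nu}$ is positive definite on a subspace of codimension $k^-(z)$. Take a maximal subspace of $B_z$ on which $q_z\geq0$.
\item[(b)] For large $\nu$, it is negative definite on a subspace of dimension $k^-(z)$. Take the sum of a maximal negative definite subspace of $B_z$ and a complement of $B_z$ in $C$.
\end{enumerate}
Negative definiteness on a fixed subspace persists when $z$ is moved slightly. By (a) and (b), $k^-$ is therefore lower semicontinuous on $Z$. So is $k^+$, by the same argument applied to $-q$. By Lemma~\ref{lem:linear}(1),
\[
 k^++k^-=2\rk(d_z|_C)+\dim B_z-\rk D_z\kappa=\dim C+\rk(d_z|_C)-\rk D_z\kappa ,
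\]
and this is locally constant by Lemma~\ref{lem:linear}(3). Hence $k^-$ is constant on $Z_0$.

By compactness, a single $\nu$ satisfies (b) for all $z\in Z_0$. Write $P_u=P_{u,\nu}$. By (a) and (b), $P_z$ is nondegenerate with exactly $k^-$ negative eigenvalues for $z\in Z_0$. The same then holds for $P_u$, for $u$ in a neighborhood of $Z_0$. Let $\cO_u\subset C$ be the sum of the positive eigenspaces of $P_u$, and let $s(u)$ be the orthogonal projection of $\kappa(u)$ to $\cO_u$. Both are smooth and equivariant.

If $s(u)=0$ then $P_u(\kappa(u))\leq0$. Suppose that zeros $u_k\notin Z$ of $s$ converge to $z\in Z_0$. After passing to a subsequence, $\kappa(u_k)/\|\kappa(u_k)\|$ converges to a unit vector $v$ with $P_z(v)\leq0$. But Proposition~\ref{prop:isotropic} gives $P_z(v)=\nu^{-1}>0$. So the zero set of $s$ in a small enough neighborhood $U_0$ is $Z_0$.

Let $z\in Z_0$. The derivative $D_zs$ is the projection of $D_z\kappa$ to $\cO_z$. By Lemma~\ref{lem:linear}(1), $P_z$ is positive definite on the image of $D_z\kappa$, so this image meets $\cO_z^\perp$ trivially. This gives the statement on kernels, and identifies the cokernel with $C/(\operatorname{im}D_z\kappa\oplus\cO_z^\perp)$. If $z$ is fixed, the subspaces in (a) and (b) can be chosen invariant. Then $\cO_z^\perp$ and the subspace in (b) are both invariant complements of the subspace in (a), so they are isomorphic representations. The statement on the cokernel follows.
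\end{proof}

The next lemma is the finite dimensional form of the count of ends in~\cite{FS}.

\begin{lem}\label{lem:ends}
Let $\T$ act smoothly on a connected manifold $U_0$, and let $s$ be a smooth equivariant section of an equivariant vector bundle $\cO$, with compact zero set. Suppose that one zero $z_0$ is fixed by $\T$, and that $\T$ acts freely on all other zeros. Suppose that
\[
 T_{z_0}U_0\cong\R^l\oplus\C^\alpha\qquad\text{and}\qquad\cO_{z_0}\cong\R^l\oplus\C^\beta,
\]
where $\T$ acts trivially on $\R$ and with weight one on $\C$, and that $D_{z_0}s$ is an isomorphism on the summands $\R^l$. Then $\alpha\leq\beta$.
\end{lem}

\begin{proof}
Suppose that $\alpha>\beta$. Adding to $\cO$ a product bundle with fiber $\C^{\alpha-\beta-1}$, with the zero section, we may assume that $\beta=\alpha-1$. Choose an equivariant linear chart at $z_0$ over which $\cO$ is a product. In this chart, add to $s$ a complex linear map $\C^\alpha\to\C^\beta$, multiplied by an invariant bump function, so as to make $D_{z_0}s$ surjective. This does not change $s$ at fixed points, and the action on the chart is free away from the fixed points. So the hypotheses still hold. Now $s$ is transverse to zero near $z_0$, and its zero set there is a disc on which $\T$ acts by rotation.

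The remaining non-transverse zeros form a compact subset of the open set where $\T$ acts freely. Working in the quotient of that open set, we make $s$ transverse by a compactly supported equivariant perturbation. The quotient of the new zero set by $\T$ is a compact $1$-manifold with exactly one boundary point, which is impossible.
\end{proof}

\begin{thm}\label{thm:deform}
Let $X$ and $Z$ be as in Section~\ref{sec:curvature}. Assume that $b_1(X)=0$, that the intersection form on $H_2(X;\R)$ is zero, and that $\chi(X)<0$. Let $z_0\in Z$ be abelian and nontrivial on every boundary component. Then the component $Z_0$ of $z_0$ in $Z$ either is noncompact or contains a second abelian representation.
\end{thm}

\begin{proof}
Suppose that $Z_0$ is compact and that $z_0$ is its only abelian point. We have $\g_{z_0}=\ft\oplus\C_{z_0}$ over all of $X$. The twisted cochains and the form $q_{z_0}$ split accordingly, into a part on which $\T$ acts trivially and a part of weight one. Let $h^1$ be the real dimension of $H^1(X;\C_{z_0})$, and let $b^\pm$ be the real dimensions of maximal positive and negative definite subspaces for $q_{z_0}$ on $H^2(X,\partial X;\C_{z_0})$. Reversing the orientation of $X$ exchanges $b^+$ and $b^-$ and does not change $Z$. So we may assume that $b^+\leq b^-$.

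The local system $\C_{z_0}$ is acyclic on $S$ by \eqref{eq:acyclic}. It is acyclic on each $L_j$, since it is a nontrivial character of a finite fundamental group. So $H^*(X,\partial X;\C_{z_0})\cong H^*(X;\C_{z_0})$. By duality, the form on $H^2$ is nonsingular, $H^3$ has dimension $h^1$, and $H^0=H^4=0$. Therefore $2\chi(X)=b^++b^--2h^1$, and
\begin{equation}\label{eq:index}
 h^1-b^+\geq-\chi(X)>0 .
\end{equation}

Take $U_0$, $\cO$ and $s$ from Proposition~\ref{prop:bundle}. The representations $T_{z_0}U_0$ and $\cO_{z_0}$ are contained in spaces of $\g$-valued cochains, so they are sums of copies of $\R$ and $\C$. By Lemma~\ref{lem:linear}(2), the kernel of $D_{z_0}s$ is $H^1(X;\g_{z_0})$. On the trivial summands, $D_{z_0}s$ is injective because $b_1(X)=0$, and surjective because the intersection form is zero. On the summands of weight one, its kernel and cokernel have real dimensions $h^1$ and $b^+$. So \eqref{eq:index} says that $\alpha>\beta$ in the notation of Lemma~\ref{lem:ends}, which is a contradiction.
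\end{proof}

\section{A standard cobordism and the proof of Theorem~\ref{thm:main}}\label{sec:cobordism}

Let $E$ be the exterior of $K(a_1,\dots,a_n;r)$. The mapping cylinder of the Seifert fibration $E\to D^2$ is an orbifold disc bundle. It has $n$ singular points, and near each it is a cone on a lens space with fundamental group $\Z/a_i$. Let $N$ be the complement of open cone neighborhoods of these points. It has the following properties.
\begin{enumerate}
\item[(N1)] The boundary of $N$ consists of the $n$ lens spaces and $E\cup H$. Here $H$ is the solid torus lying over $\partial D^2$, whose meridian is the regular fiber $f$.
\item[(N2)] The group $\pi_1(N)$ is the orbifold fundamental group of the base, so $\pi_1(E)\to\pi_1(N)$ is the quotient map to $\Gamma$. The fundamental group of the $i$th lens space maps onto a conjugate of $\langle x_i\rangle$.
\item[(N3)] $\chi(N)=1-n$, since the mapping cylinder is contractible.
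\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Glue a copy of $N$ to each end of $W$ along $E$, to obtain
\[
 X=N\cup_EW\cup_E-N .
\]
By (N1), the boundary of $X$ consists of $2n$ lens spaces and the connected manifold
\[
 S=H\cup(F\times S^1)\cup H .
\]
The group $\pi_1(S)$ is a quotient of $\pi_1(F\times S^1)$, so $\mu$ is central in it. By (N2), $\pi_1(X)$ is obtained from $\pi_1(W)$ by killing the regular fibers at the two ends. Both are homologous to $\mu^a$. So $H_1(X)\cong\Z/a$, generated by $\mu$, and $X$ is as in Section~\ref{sec:curvature}, with $b_1(X)=0$. By (N3),
\[
 \chi(X)=2g+2(1-n)<0 .
\]

Next we show that the intersection form vanishes. All homology in this paragraph has real coefficients. The two regular fibers are the same combination of $\mu$ and $\lambda$, so they represent the same nonzero class in $H_1(F\times S^1)\cong\R^{2g+2}$. Hence $b_2(\partial X)=b_1(S)=2g+1$. Since $H_3(X,\partial X)\cong H^1(X)=0$, the sequence of the pair shows that $H_2(\partial X)\to H_2(X)$ is injective and that $b_3(X)=b_0(\partial X)-1=2n$. Therefore
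\[
 b_2(X)=\chi(X)-1+2n=2g+1 .
\]
So all of $H_2(X)$ comes from the boundary, and the form is zero.

The representation $\rho_0$ kills both regular fibers, so it defines a point $z_0\in Z$. The elements $x_i$ at the two ends have the same image in $H_1(X)$. By (N2), $z_0$ is therefore nontrivial on each lens space. It is nontrivial on $S$ because $\mu$ generates $H_1(X)$. Thus Theorem~\ref{thm:deform} applies. Let $Z_0$ be the component of $z_0$, regarded as a set of representations of $\pi_1(W)$.

Each $x_i$ has finite order in $\pi_1(X)$, so the conjugacy class of $\rho(x_i)$ is constant on $Z_0$. The rest of property (1) holds by the definition of $Z$. Finally, $Z_0$ is closed in $Z$, and $Z$ is obtained from a compact set by removing the representations with $\rho(\mu)=1$. So if $Z_0$ is noncompact, then $\rho(\mu)$ comes arbitrarily close to $1$ on $Z_0$. This gives property (2).
\end{proof}

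\section{Simply connected solutions}\label{sec:solutions}

The solution in Lemma~\ref{lem:solvable} is the exterior of a disc in a homology ball that is not simply connected. The following standard construction shows that, for each $h$, this defect can be removed. It completes the proof of Theorem~\ref{thm:genus}.

\begin{prop}\label{prop:solutions}
Let $K$ be a knot in a homology sphere. For every $h$, the knot $K\#{-K}$ bounds a smooth disc in a simply connected smooth $4$-manifold, whose exterior is an $h$-solution.
\end{prop}

\begin{proof}
Let $V$ be the homology ball of Lemma~\ref{lem:solvable}, let $W$ be the disc exterior, and let $\pi=\pi_1(W)$. The group $\pi_1(V)$ is a finitely generated perfect quotient of $\pi$. So it is generated by disjoint circles $\gamma_1,\dots,\gamma_k\subset W$ that represent elements of $\pi^{(h+1)}$. Do surgery on these circles, using framings for which the spin structure of $V$ extends. This turns $V$ into a simply connected spin manifold, and turns $W$ into the exterior $W'$ of a disc in it. We have $H_1(W')=H_1(W)$, and $\pi_1(W')$ is a quotient of $\pi$.

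Let $L_j$ be the belt sphere of the $j$th surgery. A parallel copy of $\gamma_j$ bounds an immersed surface in the complement of the circles, whose fundamental group maps into $\pi^{(h)}$. Cap it off with the surgery disc to get a closed immersed surface $D_j\subset W'$. It meets $L_j$ in one point and misses the other belt spheres. Since $H_2(W)=0$, the surfaces $D_j$ and $L_j$ generate $H_2(W')$.

As $W'$ is spin, the normal Euler number of $D_j$ is even, and we make it zero by adding local double points. We then remove each double point of $\bigcup_jD_j$. If one of its sheets belongs to $D_j$, we tube the other sheet along $D_j$ into a new parallel copy of $L_j$. These are connected sums with framed spheres. They change neither the normal Euler numbers nor the images of the fundamental groups, and they change the homology classes only by multiples of the classes $L_j$. The resulting embedded surfaces show that $W'$ is an $h$-solution.
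\end{proof}

\end{document}
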